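\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\step}[1]{\smallskip\underline{\emph{#1}}}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

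\title[Soliton resolution above the threshold]{Soliton resolution far above the threshold for the intercritical inhomogeneous NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $H^1(\R^3)$ solutions to
\[
i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0
\]
at a fixed critical regularity $s\in(\frac12,1)$. Earlier classifications for this model stop at the threshold set by the ground state $Q$.

Here we go arbitrarily far above that threshold. Given any $L\geq1$, we show that if $b$ is close enough to $2$, then every solution whose scale-invariant size remains below $L$ times that of $Q$ converges in $H^1$ either to a free wave or to the sum of a free wave and a single ground state. No symmetry, decay, spectral or genericity assumption is made.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing inhomogeneous nonlinear Schr\"odinger equation
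\begin{equation}\label{NLS}
\begin{cases}i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0,\\ u|_{t=0}=u_0\in H^1(\R^3).\end{cases}
\end{equation}
It is invariant under $u\mapsto\lambda^\kappa u(\lambda^2t,\lambda x)$, where $\kappa=\frac{2-b}\alpha$, so its critical regularity is $s=\frac32-\kappa$. We fix $s\in(\frac12,1)$, which is the range of regularities of the cubic equation with $0<b<1$. We regard $\alpha>0$ as the free parameter, with
\[
b=2-(\tfrac32-s)\alpha .
\]

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution to $\Delta Q-Q+|x|^{-b}Q^{1+\alpha}=0$. It generates the standing waves $e^{i\omega t}Q_\omega$, where $Q_\omega(x)=\omega^{\kappa/2}Q(\sqrt\omega x)$. We measure solutions by the scale-invariant quantity
\[
\cS(u)=\|u\|_{L^2}^{2(1-s)}\|\nabla u\|_{L^2}^{2s}.
\]

Below the mass-energy of $Q$, solutions with $\cS(u_0)<\cS(Q)$ are global \cite{Farah}. They are known to scatter for various ranges of $(b,\alpha)$; see \cite{FG,MMZ,Campos,CFGM,CC}. At the mass-energy of $Q$, the dynamics of the cubic equation were classified by Campos and Murphy \cite{CM} and by Campos, Farah and Murphy \cite{CFM}, following Duyckaerts and Roudenko \cite{DR}. For the homogeneous cubic equation with radial data, Nakanishi and Schlag \cite{NS} reached slightly above the threshold.

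These results are the first cases of the \emph{soliton resolution conjecture}, which predicts that a bounded solution splits into solitary waves and radiation. For large solutions of non-integrable Schr\"odinger equations, the available theorems separate the radiation from a localized remainder, but they do not identify the remainder. We refer to Tao \cite{Tao04,Tao07}, to Liu and Soffer \cite{LS}, and to the recent works \cite{Jia,HJW}.

Our main result identifies the remainder for \eqref{NLS}, at any prescribed distance above the threshold, when $b$ is close to $2$.

\begin{theorem}[Soliton resolution]\label{T:main}
Let $s\in(\frac12,1)$ and $L\geq1$. There exists $\alpha_0>0$ such that the following holds for $0<\alpha<\alpha_0$. Let $u:[0,T_+)\to H^1(\R^3)$ be a maximal solution to \eqref{NLS} with
\begin{equation}\label{hyp}
\limsup_{t\to T_+}\cS(u(t))\leq L\,\cS(Q).
\end{equation}
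Then $T_+=\infty$, and there exists $u_+\in H^1$ such that one of the following holds.
\begin{itemize}
\item[i)] $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to\infty$.
\item[ii)] There exist $\omega_+>0$ and a $C^1$ function $\theta$ with $\theta'(t)\to\omega_+$ such that
\[
\lim_{t\to\infty}\|u(t)-e^{i\theta(t)}Q_{\omega_+}-e^{it\Delta}u_+\|_{H^1}=0.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The data need not be radial or of finite variance, the energy is not restricted beyond \eqref{hyp}, and $u$ is not assumed ever to approach $Q$. In particular, there are no breathers and no excited states of size at most $L\,\cS(Q)$. To our knowledge, this is the first classification for an intercritical equation of the form \eqref{NLS} that extends arbitrarily far above the threshold.
\end{remark}

\begin{remark}
We do not prove the full conjecture. The number $\alpha_0$ depends on $L$ and comes from a compactness argument, so the cubic equation is not covered. Some relation between $\alpha$ and $L$ is needed for the stated conclusion, since \eqref{NLS} has excited states. We also do not describe the solutions that violate \eqref{hyp}, among which are all those that blow up.
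\end{remark}

The proof has three main steps.

In the first step (Section~\ref{Sec:limit}), we show that the limits of $u(t+\cdot)$ as $t\to\infty$ are radial and \emph{non-radiating}: they carry no free wave in either time direction.

In the second step (Section~\ref{Sec:rigidity}), we show that nonzero non-radiating solutions stay close to the ground state. As $\alpha\to0$, the potential $|x|^{-b}|u|^\alpha$ approaches the critical Hardy potential $\frac14|x|^{-2}$, and $w=|x|^{1/2}u$ approaches a solution to the free equation in \emph{two} dimensions. Almost all of the kinetic energy lies in an Airy layer at $\log|x|\sim-\alpha^{-1/3}$. In the limit, this layer becomes a boundary condition at the origin:
\[
w\approx-q(t)\log|x|+p(t),\qquad p=-\tfrac1{1-s}\,q\,(\log|q|+c_0).
\]
The absence of radiation makes $p$ and $q$ holomorphic in the upper half-plane. A monodromy argument then forces $q(t)=ce^{i\omega t}$.

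In the third step (Section~\ref{Sec:modulation}), we prove a global local-smoothing estimate for the difference between the radial part of $u$ and a modulated ground state. The mass of this difference is not assumed small. The required spectral information is computed explicitly in the limit.

The main difficulty is that the nonlinear potential is never small: it has critical strength over a number of scales that diverges as $\alpha\to0$. A single coercivity estimate, proved in Section~\ref{Sec:spectral}, handles this in both the second and third steps. The pieces are assembled in Section~\ref{Sec:closure}.

Several ideas come from earlier work. The double Duhamel argument and the incoming/outgoing decomposition are adapted from \cite{Tao04,Tao07}. The reduction of asymptotics to a rigidity statement follows Martel and Merle \cite{MM}, and the modulation scheme is Weinstein's \cite{W}. Komech and Komech \cite{KK} used the time spectrum of limiting solutions to prove global attraction for the Klein--Gordon equation with a point nonlinearity. Analytic continuation was used to exclude non-radiating states of linear point interactions in \cite{CCLR}. For planar point nonlinearities, see \cite{CCT}.

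\section{Preliminaries}\label{Sec:prelim}

The parameter $\alpha$ is always small. Implicit constants may depend on $s$ and on the number $\Lambda$ in \eqref{Lambda} below. They do not depend on $\alpha$ or $u$ unless we say so. We integrate over $\R^3$ with respect to $dx/4\pi$ and write $r=|x|$. The \emph{spectrum} of a function $f(t)=\int e^{i\nu t}\hat f(\nu)\,d\nu$ is the support of $\hat f$.

\subsection{Normalization}
Set $\beta=(1-s)\alpha$. Let $j$ be the first positive zero of the Bessel function $J_{1/\beta}$, and let $\mu=(\beta j/2)^2$. By \cite[\S10.21(vii)]{DLMF}, there is $c_1>0$ such that
\begin{equation}\label{mu}
\mu=\tfrac14+c_1\beta^{2/3}+\mathcal O(\beta^{4/3}).
\end{equation}
Multiplying $u$ and $Q$ by a constant, we rewrite \eqref{NLS} as
\[
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=V(u)u,\qquad V(u)=\mu r^{-2}\bigl(\beta^{1/3}r^\kappa|u|\bigr)^\alpha .
\]
We use this form from now on, and set
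\[
M=\int|u|^2,\quad \cK=\int|\nabla u|^2,\quad\cP=\int V(u)|u|^2,\quad E=\tfrac12\cK-\tfrac1{\alpha+2}\cP .
\]
We will work under the bounds
\begin{equation}\label{Lambda}
M\leq\Lambda,\qquad\cK\leq\Lambda/\beta .
\end{equation}

\subsection{Well-posedness and the ground state}
By Genoud and Stuart \cite{GS}, the equation has unique maximal solutions in $C_tH^1\cap C^1_tH^{-1}$. They conserve $M$ and $E$, and they continue as long as the $H^1$ norm stays bounded.

Fix $\alpha$. Since $0<s<1$, H\"older and Sobolev show that $V$ maps bounded sets of $H^1$ to bounded sets of $L^\rho$ for all $\rho$ near $\frac32$. Hence $F(u)$ is bounded in $L^1\cap L^{6/5}$. By Rellich's theorem, $F$ is weakly continuous, and $V(u_n)\to0$ in $L^{3/2}$ if $u_n\rightharpoonup0$ in $H^1$. Choosing $\rho>\frac32$ in the Strichartz estimates gives uniqueness in $L^\infty_tH^1$.

We use the endpoint Strichartz estimates in their Lorentz form \cite{KT}, with the space $L^2_tL^{6,2}_x$ and its dual. We also use the inequalities
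\[
\|f/r\|_{L^2}\lesssim\|f\|_{L^{6,2}}\qtq{and}\|f\|_{L^{6/5,2}}\lesssim\|rf\|_{L^2}.
\]

For the existence and uniqueness of $Q$, see \cite{GS,Y}. The sharp Gagliardo--Nirenberg inequality and the Pohozaev identities \cite{Farah} read
\begin{gather}
\tfrac{2+\alpha s}{2+\alpha}\cP(f)\leq\bigl(\cS(f)/\cS(Q)\bigr)^{\alpha/2}\cK(f),\label{GN}\\
\cP(Q)-\cK(Q)=M(Q),\qquad\beta\cK(Q)=(2+\alpha s)M(Q).\label{Poh}
\end{gather}

\subsection{Radial variables}
For radial $u$, we write $u=r^{-1}v=r^{-1/2}w$ and $y=\log r$. A prime on a function of $y$ denotes $\partial_y$. When a radial function such as $Q_\omega$ is viewed as a function of $y$, we mean its representative $w$. The equation becomes
\begin{equation}\label{weq}
ie^{2y}\partial_tw+w''-\tfrac14w+\cV(w)w=0,\qquad\cV(w)=\mu e^{\beta y}|\beta^{1/3}w|^\alpha .
\end{equation}
Moreover,
\[
M=\int e^{2y}|w|^2dy,\quad\cK=\int|w'|^2+\tfrac14|w|^2\,dy,\quad\cP=\int\cV(w)|w|^2dy,
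\]
and $\|w\|_{L^2_y}=\|u/r\|_{L^2}$. We write $(f,g)=\int fg\,e^{2y}dy$.

Since $|w|^2\lesssim\cK$ and $|v|^4\lesssim M\cK$, the bounds \eqref{Lambda} and \eqref{mu} imply
\begin{equation}\label{crude}
\cV(w)\leq\tfrac14+C\beta^{2/3}\quad(y\leq0),\qquad\cV(w)\lesssim e^{-(s-\frac12)\alpha y}\quad(y\geq0).
\end{equation}

Finally, let $\cX=L^2(e^{-|y|/2}dy)$. Let $\cH$ be the $L^2$ space with weight $\langle y\rangle^{-4}$ for $y<0$ and $\langle y\rangle^{-5/2}$ for $y>0$.

\section{Spectral properties of the reference operator}\label{Sec:spectral}

Let $\varphi$ be the multiple of $J_{1/\beta}(je^{\beta y/2})$ with $\varphi'(0)=-1$. Then
\[
\varphi''=(\tfrac14-\mu e^{\beta y})\varphi,\qquad\varphi(0)=0,\qquad\varphi>0\text{ on }(-\infty,0).
\]
Multiplying the equation by $\varphi'$ and integrating gives
\begin{equation}\label{phi-norm}
\beta\int_{-\infty}^0\mu e^{\beta y}\varphi^2\,dy=1.
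\end{equation}
The positivity of $\varphi$ gives
\begin{equation}\label{subcrit}
\int_{-\infty}^0|f'|^2+(\tfrac14-\mu e^{\beta y})|f|^2\,dy\geq0\qtq{for}f\in H^1_0(-\infty,0).
\end{equation}

\begin{lemma}[The Airy layer]\label{L:airy}
Let $a_\beta(\eta)=\beta^{1/3}\varphi(\beta^{-1/3}\eta)$ for $\eta\leq0$. As $\beta\to0$, $a_\beta$ converges in $C^1_{loc}$ to a function $a$ that is positive for $\eta<0$ and satisfies $\int a^2=4$. Moreover, $\varphi\to-y$ locally uniformly, and
\[
a_\beta\lesssim e^\eta,\qquad\varphi\lesssim|y|,\qquad\varphi\sim|y|\text{ on }[-\beta^{-1/3},0],\qquad|\varphi'|\lesssim\varphi\text{ on }(-\infty,-1].
\]
\end{lemma}

\begin{proof}
We have $a_\beta''=\beta^{-2/3}(\frac14-\mu e^{\beta^{2/3}\eta})a_\beta$, with $a_\beta(0)=0$ and $a_\beta'(0)=-1$. By \eqref{mu}, the coefficient converges to $-c_1-\frac\eta4$. This gives the convergence. The limit is a nontrivial nonnegative solution to an ODE, so it is positive for $\eta<0$.

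The coefficient exceeds $1$ to the left of a fixed point, and $a_\beta(-\infty)=0$. Thus $a_\beta\lesssim e^\eta$ by the maximum principle, and \eqref{phi-norm} gives $\int a^2=4$. The last bound follows from $|\varphi''|\leq\varphi$ and Harnack's inequality. The remaining claims follow from the $C^1$ convergence and the decay of $a_\beta$.
\end{proof}

Fix $\gamma\in(2(1-s),1)$, which is possible because $s>\frac12$. Set $c_*=\frac\gamma{1-s}-1>1$ and define
\[
\cV_0(y)=\mu e^{\beta y}\quad(y\leq0),\qquad\cV_0(y)=\mu e^{-c_*\beta y}\quad(y\geq0).
\]
With this choice, we have pointwise
\begin{equation}\label{envelope}
\beta^{1/3}|w|\lesssim\min\{1,e^{-\gamma y}\}\implies\cV(w)\leq\cV_0+C\beta .
\end{equation}
For $f\in H^1(\R)$, let $y_*=-\beta^{-1/3}$ and define $q[f]=f(y_*)/\varphi(y_*)$,
\[
\cD(f)=\int_{-\infty}^{-1}\varphi^2|(f/\varphi)'|^2,\qquad
\|f\|_*^2=\beta\int_\R|f|^2+\cD(f)+\int_{-1}^\infty|f'|^2+\int_{-1}^1|f|^2.
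\]

\begin{proposition}[Coercivity]\label{P:coercive}
For $f\in H^1(\R)$ and $y_*\leq y\leq-1$,
\begin{equation}\label{poincare}
\bigl|\tfrac{f(y)}{\varphi(y)}-q[f]\bigr|^2\lesssim\tfrac1{|y|}\cD(f),\qquad\beta\int_{-\infty}^{-1}|f-q[f]\varphi|^2\lesssim\beta^{1/3}\cD(f).
\end{equation}
Consequently, $|q[f]|+\|f\|_\cH\lesssim\|f\|_*$. For each $A>0$ there exist $C,Y>0$ such that, for small $\beta$,
\begin{equation}\label{coercive}
\tfrac1C\|f\|_*^2\leq\int_\R|f'|^2+(\tfrac14-\cV_0-A\beta)|f|^2\,dy+C\int_{-Y}^Y|f|^2\,dy.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1:} The first bound in \eqref{poincare} follows from Cauchy--Schwarz and $\varphi\sim|y|$. Integrating it gives the second bound on $[y_*,-1]$.

On $(-\infty,y_*)$, the function $g=f-q[f]\varphi$ vanishes at $y_*$. Translating \eqref{subcrit} by $y_*$, we find
\[
\cD(f)\geq\int_{-\infty}^{y_*}|g'|^2+(\tfrac14-\mu e^{\beta y})|g|^2\geq\tfrac14(1-e^{\beta y_*})\int_{-\infty}^{y_*}|g|^2 .
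\]
As $1-e^{\beta y_*}\sim\beta^{2/3}$, this proves \eqref{poincare}.

It follows that $|f(y)|\lesssim\langle y\rangle\|f\|_*$ on $[y_*,0]$. We also have $|f(y)|\lesssim\langle y\rangle^{1/2}\|f\|_*$ for $y>0$, and $\langle y\rangle^{-4}\leq\beta$ for $y<y_*$. Thus $\|f\|_\cH\lesssim\|f\|_*$.

\textbf{Step 2:} Let $A'=A+1$. Integration by parts gives
\[
\int_{-\infty}^{-1}|f'|^2+(\tfrac14-\mu e^{\beta y})|f|^2=\cD(f)+\tfrac{\varphi'(-1)}{\varphi(-1)}|f(-1)|^2.
\]
Averaging the first bound in \eqref{poincare} near $y=-Y$, we get $|q[f]|^2\lesssim Y^{-1}\cD(f)+\int_{-Y}^0|f|^2$. Since $\beta\int_{-\infty}^0\varphi^2\lesssim1$, for $Y$ large and $\beta$ small we obtain
\[
A'\beta\int_{-\infty}^{-1}|f|^2\leq\tfrac12\cD(f)+C\int_{-Y}^0|f|^2 .
\]

\textbf{Step 3:} Fix $c\in(1,c_*)$. Reflecting and dilating \eqref{subcrit} gives
\[
\int_0^\infty c^{-2}|g'|^2+(\tfrac14-\mu e^{-c\beta y})|g|^2\geq0\qtq{for}g\in H^1_0(0,\infty).
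\]
We multiply this by $1-4A'\beta$. If $Y$ is large, then $(1-4A'\beta)e^{-c\beta y}\geq e^{-c_*\beta y}$ for $y\geq Y$. Therefore
\[
\int_0^\infty|g'|^2+(\tfrac14-\cV_0-A'\beta)|g|^2\geq(1-c^{-2})\int_0^\infty|g'|^2-C\int_0^Y|g|^2 .
\]
We apply this to $g=f-f(0)(1-y)_+$ and add Step~2. The boundary values $|f(0)|^2$ and $|f(-1)|^2$ are absorbed by interpolation on $[-1,0]$. This yields \eqref{coercive}.
\end{proof}

\section{Bounded solutions converge to radial non-radiating solutions}\label{Sec:limit}

In this section, $u$ is a solution obeying \eqref{Lambda} on $[0,\infty)$. Since $F(u)$ is bounded in $L^1$, the dispersive estimate gives
\begin{equation}\label{disp}
\bigl|\tfrac d{dt}\langle u(t_0+t),e^{it\Delta}\psi\rangle\bigr|\lesssim_{u,\psi}|t|^{-3/2}
\end{equation}
for Schwartz $\psi$, uniformly in $t_0$. In particular, $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$.

\begin{lemma}[Frequency localization]\label{L:tight}
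We have $\sup_{t\geq0}\|P_{>N}u(t)\|_{H^1}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
In this proof, the constants and the small number $\delta>0$ depend on $u$ and $\alpha$. Let $P_N$ localize smoothly to $\frac N2\leq|\xi|\leq2N$. It suffices to show that
\[
\|P_Nu(t_0)\|_{L^2}\lesssim\eps_N:=\|P_Nu_0\|_{L^2}+\|P_Nu_+\|_{L^2}+N^{-1-\delta},
\]
uniformly in $t_0\geq0$, for large dyadic $N$.

Choose $\rho>\frac32$ with $V(u)\in L^\infty_tL^\rho_x$. Let $(a,m)$ be the admissible pair with $\frac2m=1-\frac1\rho$, so that $a>2$. Set $\tau=N^{-2}$ and $h(t)=u(t+\tau)-u(t)$. As $F(u)\in L^\infty_tL_x^{m'}$, Strichartz gives
\[
h(t)=(e^{i\tau\Delta}-1)u(t)+\mathcal O_{L^2}(N^{-1-\delta}).
\]
Thus $\|h(t)\|_{L^2}\lesssim N^{-1}$, and it is enough to prove $\|P_Nh(t_0)\|_{L^2}\lesssim\eps_N$.

We have $(i\partial_t+\Delta)h=-f$, where $|f|\lesssim W|h|$ and $W=V(u(\cdot+\tau))+V(u)$. By Strichartz,
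\[
\|f\|_{L^{a'}_tL^{m'}_x(J\times\R^3)}\lesssim|J|^{1-2/a}N^{-1}\qtq{for}|J|\leq1 .
\]
Since $b$ is close to $2$, we also have $\|W\|_{L^6(|x|>R)}\lesssim R^{-5/4}$. Hence $\|f\|_{L^{3/2}(|x|>R)}\lesssim R^{-5/4}N^{-1}$.

Let $f_2$ be the restriction of $f$ to the set where $|t-t_0|>N^{-1/2}$ and $|x|<\frac N{10}|t-t_0|$. Summing the last two estimates over unit time intervals, we see that $f-f_2$ contributes $\mathcal O(N^{-1-\delta})$ in $L^2$ to any Duhamel integral.

We now apply the Duhamel formula from time $0$ and, in the weak sense, from time $+\infty$. This gives
\[
P_Nh(t_0)=B_\pm+\mathcal O_{L^2}(\eps_N),
\]
where $B_-$ and $B_+$ are the contributions of $f_2$ from $t<t_0$ and from $t>t_0$, respectively. If $t<t_0<t'$ and $(t,x),(t',x')$ lie in the support of $f_2$, then $|x-x'|\leq\frac N{10}|t-t'|$. By non-stationary phase, the kernel of $P_N^2e^{i(t-t')\Delta}$ is $\mathcal O(N^3(N^2|t-t'|)^{-10})$ there. As $f\in L^\infty_tL^1_x$, we get $|\langle B_-,B_+\rangle|\lesssim N^{-13}$. Hence $\|P_Nh(t_0)\|_{L^2}^2\lesssim\eps_N^2$.
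\end{proof}

Let $u^\circ$ denote the spherical mean of $u$, and let $u^\perp=u-u^\circ$.

\begin{lemma}[The non-radial part disperses]\label{L:perp}
On $[0,\infty)$, we have $u^\perp/r\in L^2_{t,x}$ and $F(u)-F(u^\circ)\in L^2_tL^{6/5,2}_x$.
\end{lemma}

\begin{proof}
We begin with a resolvent bound, proved by a multiplier as in \cite{BPST}. Let $l\geq1$ and $\Im k>0$, and let $v$ be the decaying regular solution to
\[
-v_{rr}+l(l+1)r^{-2}v-k^2v=g,\qquad g\in C_c^\infty(0,\infty).
\]
Multiplying by $r\,\overline{(v_r-ikv)}$ and taking the real part, we obtain
\[
\tfrac12\|v_r-ikv\|_{L^2}^2+\tfrac12l(l+1)\|v/r\|_{L^2}^2\leq\|rg\|_{L^2}\|v_r-ikv\|_{L^2}.
\]
Thus $\|v/r\|_{L^2}\leq\|rg\|_{L^2}$. By Plancherel in $t$, the Duhamel operator on functions of spherical mean zero maps $r^{-1}L^2_{t,x}$ to $rL^2_{t,x}$ with norm at most $1$.

Now let $U=\max\{|u|,|u^\circ|\}$. Splitting according to whether $r^\kappa U\leq\beta^{-2}$, we find
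\[
|F(u)-F(u^\circ)|\leq(\tfrac13r^{-2}+W)|u^\perp|,\qquad\int W^{3/2}\lesssim\beta^4\int r^{-2s}U^2\lesssim\beta^3,
\]
where we used Hardy's inequality and \eqref{Lambda}.

The function $u^\perp$ solves the Schr\"odinger equation whose source is the non-radial part of $F(u)-F(u^\circ)$. On any bounded interval $[0,T]$, the norms $X_1=\|u^\perp/r\|_{L^2_{t,x}}$ and $X_2=\|u^\perp\|_{L^2_tL^6_x}$ therefore obey
\[
X_1\leq C+\tfrac13X_1+C\beta^2X_2,\qquad X_2\lesssim1+X_1+\beta^2X_2 .
\]
Hence both are bounded independently of $T$, and the lemma follows.
\end{proof}

We call a solution $U\in L^\infty(\R;H^1)$ \emph{non-radiating} if $e^{-it\Delta}U(t)\rightharpoonup0$ as $t\to\pm\infty$. Let $\cN(\Lambda)$ be the set of radial non-radiating solutions that obey \eqref{Lambda} for all $t\in\R$. Let $\cA(u)$ be the set of weak $H^1$ limit points of $u(t)$ as $t\to\infty$. It is weakly compact and connected.

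\begin{proposition}\label{P:omega}
If $t_n\to\infty$ and $u(t_n)\rightharpoonup f$, then $f=U(0)$ for some $U\in\cN(\Lambda)$. Moreover, $r^{1/2}u^\circ(t_n)\to r^{1/2}f$ in $L^2_y\cap L^\infty_y$.
\end{proposition}

\begin{proof}
Along a subsequence, $u(t_n+\cdot)$ converges weakly in $H^1$, locally uniformly in time, to a solution $U$ obeying \eqref{Lambda}. By Lemma~\ref{L:perp}, $U$ is radial.

Integrate \eqref{disp}, with $t_0=t_n$, from $t>0$ to $+\infty$, or from $-t_n$ to $t<0$. The boundary terms $\langle e^{it_n\Delta}u_+,\psi\rangle$ and $\langle e^{it_n\Delta}u_0,\psi\rangle$ tend to zero. We conclude that $|\langle U(t),e^{it\Delta}\psi\rangle|\lesssim_{u,\psi}|t|^{-1/2}$, so $U$ is non-radiating.

By Lemma~\ref{L:tight}, $u(t_n)\to f$ in $H^1_{loc}$. This gives the last claim on $\{y\leq Y\}$. On $\{y>Y\}$, both norms are $\mathcal O_u(e^{-Y/2})$.
\end{proof}

\section{Non-radiating solutions stay close to the ground state}\label{Sec:rigidity}

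\subsection{Uniform bounds}

\begin{lemma}[Exterior decay]\label{L:exterior}
Let $u\in\cN(\Lambda)$ satisfy $\sup_t\|v(t)\|_{H^1(1,\infty)}\leq B$. For $0<\eps<1$ and $R\geq1$,
\[
\mathcal E(R):=\sup_t\|v_r(t)\|_{L^2(R,\infty)}\lesssim_{B,\eps}R^{\eps-1}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Regard $\tilde v=\chi v$ as a function on the line. Then
\[
(i\partial_t+\partial_r^2)\tilde v=-\chi f+[\partial_r^2,\chi]v,\qquad f=r^{-2}\cV(w)v,
\]
and \eqref{crude} gives $|f_r|\lesssim r^{-2}(|v_r|+|v|/r)$.

Let $R\geq4$ and $N=R^{\eps-1}$. We decompose $\tilde v_r(t_0)$ using the Fourier multipliers $\chi(\pm D/N)$ and their complement. The low-frequency piece is $\mathcal O(N)$ in $L^2$.

To estimate the piece $\chi(D/N)\tilde v_r(t_0)$ on $(2R,\infty)$, take $\psi\in C_c^\infty(2R,\infty)$ with $\|\psi\|_{L^2}=1$. Set $\Psi(t)=e^{it\partial_r^2}\chi(D/N)\psi$ for $t\geq0$. If $r'>2R$ and $r<R+Nt$, then $d=r'-r+2Nt\geq R+Nt$. By non-stationary phase, the kernel of $e^{it\partial_r^2}\chi(D/N)$ and its derivative are $\mathcal O_k((Nd)^{-k})$ there, and $Nd\geq d^\eps$. Hence
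\[
\|\Psi(t)\|_{H^1(r<R+Nt)}\lesssim_\eps(R+Nt)^{-3}.
\]
It follows that
\[
\bigl|\tfrac d{dt}\langle\tilde v_r(t_0+t),\Psi(t)\rangle\bigr|\lesssim_{B,\eps}(R+Nt)^{-2}\bigl(\mathcal E(R)+R^{-1}\bigr).
\]
The pairing tends to zero as $t\to\infty$. Indeed, $\tilde v$ agrees with the odd extension of $v$ on $\{r>2\}$, and $u$ is non-radiating. We may therefore integrate over $t>0$.

The piece $\chi(-D/N)\tilde v_r(t_0)$ is treated in the same way, using $t<0$. Altogether,
\[
\mathcal E(2R)\lesssim_{B,\eps}R^{\eps-1}+R^{-\eps}\mathcal E(R).
\]
Starting from $\mathcal E\leq B$, finitely many iterations give the result.
\end{proof}

\begin{proposition}\label{P:bounds}
For $u\in\cN(\Lambda)$, we have, uniformly in $t$,
\begin{equation}\label{bounds}
|\cK-\cP|+\|w\|_*\lesssim1,\qquad\beta^{1/3}|w|\lesssim\min\{1,e^{-\gamma y}\},\qquad\mathcal E(R)\lesssim R^{-1/2}.
\end{equation}
For $R,T\geq1$,
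\begin{equation}\label{virial}
\Bigl|4E-\tfrac{2\alpha s}{\alpha+2}\,\tfrac1T\int_0^T\cP\,dt\Bigr|\lesssim R^{-1}+C_RT^{-1}.
\end{equation}
Finally, if $u\neq0$, then $\sup_t\cS(u(t))\geq\cS(Q)$.
\end{proposition}

\begin{proof}
\step{Step 1. The virial identity.} Let $\phi_R(r)=r(1-\chi(r/R))$, with $\chi$ as above, and let $J_R=\Im\int\phi_R\bar vv_r\,dr$. The localized virial identity and \eqref{crude} give
\begin{equation}\label{vir-id}
\tfrac d{dt}J_R=4E-\tfrac{2\alpha s}{\alpha+2}\cP+\mathcal O\bigl(\mathcal E(R)^2+R^{-2}\bigr).
\end{equation}
For $H^1$ solutions, this is justified as usual by taking difference quotients along the flow of $\phi_R\partial_r$, since $rF(u)\in L^2$.

Lemma~\ref{L:exterior}, for now with $B$ depending on $\alpha$, gives $\mathcal E(R)\to0$. Averaging in time and then letting $R\to\infty$, we get
\begin{equation}\label{avg}
4E=\lim_{T\to\infty}\tfrac{2\alpha s}{\alpha+2}\,\tfrac1T\int_0^T\cP\,dt .
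\end{equation}
By \eqref{crude}, $\cP\lesssim\cK\lesssim\beta^{-1}$. Hence $0\leq E\lesssim1$ and $|\cK-\cP|\lesssim1$.

The identity \eqref{avg} says that $\cK-\frac{2+\alpha s}{2+\alpha}\cP$ has time average zero. Suppose $\sup_t\cS(u(t))<\cS(Q)$. Then \eqref{GN} shows that $\cK$ and $\cP$ have time average zero, so $E=0$ by \eqref{avg}. But \eqref{GN} also gives $E\geq(\frac12-\frac1{2+\alpha s})\cK$. Hence $u=0$.

\step{Step 2. The uniform bounds.} By \eqref{crude},
\begin{equation}\label{grad}
\int|w'|^2=\cK-\cP+\int(\cV(w)-\tfrac14)|w|^2\leq\cK-\cP+C\beta^{2/3}\cK+CM\lesssim\beta^{-1/3}.
\end{equation}
Therefore $|w|^2\leq2\|w\|_{L^2_y}\|w'\|_{L^2_y}\lesssim\beta^{-2/3}$. It follows that $\cV(w)\leq\cV_0+C\beta$ for $y\leq0$. For $y\geq0$ we use $\cV(w)\lesssim1$. Then \eqref{coercive} gives
\[
\|w\|_*^2\lesssim\cK-\cP+CM\lesssim1 .
\]

Lemma~\ref{L:exterior} now applies with $B\lesssim1$. Since $|v(r)|^2\lesssim M^{1/2}\mathcal E(r)$, we obtain $|w|\lesssim e^{-\gamma y}$ for $y\geq0$. This proves \eqref{bounds}.

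Finally, $|\varphi'|\lesssim\varphi$ on $(-\infty,-1]$ gives $\int_{-\infty}^0e^{2y}|w'|^2\lesssim\|w\|_*^2+M$. Thus $|J_R|\leq C_R$, and \eqref{vir-id} implies \eqref{virial}.
\end{proof}

\begin{lemma}[Size of the ground state]\label{L:size}
We have $M(Q)\sim1$ and $\cS(Q)\sim\beta^{-s}$, with constants depending only on $s$.
\end{lemma}

\begin{proof}
Let $m=M(Q)$. By \eqref{Poh}, $\cS(Q)\sim m\beta^{-s}$.

Consider the test function $w=\varphi\mathbf 1_{y<0}$. By \eqref{phi-norm} and Lemma~\ref{L:airy}, it has $M\lesssim1$, $\cK=\beta^{-1}$ and $\cP=\beta^{-1}(1+\mathcal O(\alpha))$. Then \eqref{GN} gives $\cS(Q)^{\alpha/2}\leq(1+C\alpha)(C\beta^{-s})^{\alpha/2}$. Hence $m\lesssim1$.

For the lower bound, \eqref{grad} and \eqref{Poh} give $\int|Q'|^2\lesssim m\beta^{-1/3}$. Thus $\beta^{1/3}Q\leq Cm^{1/2}$, that is,
\[
\cV(Q)\leq\mu e^{\beta(y-y_0)},\qtq{where}e^{-(1-s)y_0}=Cm^{1/2}.
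\]
By \eqref{coercive}, we have $\int|f'|^2+(\frac14-\mu e^{\beta y})|f|^2\geq-C\int e^{2y}|f|^2$ for all $f$. Translating by $y_0$, we find
\[
-m=\cK(Q)-\cP(Q)\geq-Ce^{-2y_0}m .
\]
So $y_0$ is bounded above, and $m\gtrsim1$.
\end{proof}

\subsection{Rigidity for the limit problem}
Let $K_0$ be the modified Bessel function. For $\nu>0$, we have $K_0(\sqrt\nu e^y)=-y-\ell(\nu)+o(1)$ as $y\to-\infty$, where $\ell(\nu)=\frac12\log\nu+\ell(1)$. We say that a bounded function $f$ has \emph{mean zero} if $T^{-1}\int\chi(t/T)f(t)\,dt\to0$ as $T\to\infty$ for all $\chi\in C_c^\infty$.

\begin{lemma}\label{L:rigid}
Let $c_0\in\R$, let $q:\R\to\C$ be bounded and continuous, and let $p=-\frac1{1-s}q(\log|q|+c_0)$. Suppose that $p$ and $q$ have mean zero and spectrum in $[0,\infty)$, and that
\[
\hat p+\ell(\nu)\hat q=0\qtq{on}(0,\infty).
\]
Then either $q=0$, or $q=ce^{i\omega t}$ with $\omega>0$ and $(1-s)\ell(\omega)=\log|c|+c_0$.
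\end{lemma}

\begin{proof}
Suppose $q\not\equiv0$. Both $p$ and $q$ extend to bounded holomorphic functions on the upper half-plane $\C_+$, continuous up to $\R$. In particular, the real zeros of $q$ form a closed null set.

\step{Step 1. Reflection.} The function $h=-(1-s)p/q-c_0$ is meromorphic in $\C_+$. It equals $\log|q|$ at the real points where $q\neq0$, so it extends across these points by Schwarz reflection. Let
\[
\Omega=\C\setminus\{z:\Im z\leq0,\ q(\bar z)=0\}.
\]
This set is open and connected. For $z\in\Omega$ with $\Im z<0$, define $q(z)$ by the identity
\begin{equation}\label{reflect}
e^{2h(z)}=q(z)\overline{q(\bar z)},
\end{equation}
and set $p=-\frac1{1-s}q(h+c_0)$. This extends $p$ and $q$ to single-valued holomorphic functions on $\Omega$.

\step{Step 2. Monodromy.} For $z\in\C_+$, let
\[
\mathcal T(z)=\int_0^\infty\bigl(e^{-\tau}q'(z)-q'(z+i\tau)\bigr)\frac{d\tau}\tau .
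\]
The integral converges, since $|q'(z)|\lesssim1/\Im z$. As $\log\nu=\int_0^\infty(e^{-\tau}-e^{-\nu\tau})\frac{d\tau}\tau$, the function $\mathcal T$ is obtained from $q'$ by the Fourier multiplier $\log\nu$. Thus, on the line $\Im z=1$, the bounded function $p'+\frac12\mathcal T+\ell(1)q'$ has spectrum in $\{0\}$, and so it is constant. It follows that $\mathcal T$ has a single-valued holomorphic extension to $\Omega$.

Deforming the ray of integration, we write, for $0<\Im z<2$,
\[
\mathcal T(z)=-H(z)+A(z)q'(z)-\int_{2i}^{i\infty}\frac{q'(\zeta)}{\zeta-z}\,d\zeta,\qquad H(z)=\int_z^{2i}\frac{q'(\zeta)-q'(z)}{\zeta-z}\,d\zeta,
\]
where $A(z)=-\log(2+iz)+\text{const}$. Both $A$ and the integral over $[2i,i\infty)$ are holomorphic for $\Im z<2$. Hence $H$ has a single-valued extension to $\Omega\cap\{\Im z<2\}$.

On the other hand, the integrand of $H$ is holomorphic on $\Omega\times\Omega$. So $H$ can be continued along any path in $\Omega$ by dragging the path of integration. Let $\Gamma\subset\Omega$ be the boundary of a rectangle whose top side lies on $\Im z=1$. Continuing $H$ once around $\Gamma$, we obtain
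\[
\oint_\Gamma\frac{q'(\zeta)-q'(z)}{\zeta-z}\,d\zeta=0
\]
for $z$ near the base point, and hence for all $z\in\Omega$. Thus, inside $\Gamma$, $q'$ agrees with its Cauchy integral and extends holomorphically.

The complement of $\Omega$ consists of a null subset of $\R$ and a countable set, so we may take $\Gamma$ arbitrarily large. We conclude that $q$ is entire. Then $H$ is entire, and hence so are $\mathcal T$ and $p$.

\step{Step 3. Conclusion.} Now $h$ is meromorphic on $\C$, and the right-hand side of \eqref{reflect} is entire. So $h$ has no poles and $q$ has no zeros. The canonical factorization \cite{Duren} then reads $q(z)=e^{i\omega z}O(z)$, with $\omega\geq0$ and $O$ outer.

The spectrum of $p$ lies in $\{0\}\cup[\omega,\infty)$. Since $p$ has mean zero, $e^{-i\omega z}p$ is bounded in $\C_+$. Thus $h$ belongs to the Smirnov class. Its boundary values $\log|q|$ are real and lie in $L^1(\langle t\rangle^{-2}dt)$. By Smirnov's theorem \cite{Duren}, $h$ is their Poisson integral. Hence $h$ is real-valued, and therefore constant.

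It follows that $|q|$ is constant on $\R$, so $O$ is constant. Since $q$ has mean zero, $\omega>0$. The last identity follows from $p=-\ell(\omega)q$.
\end{proof}

\subsection{Convergence to the limit problem}
Let $c_0=\frac14\int a^2\log a$, with $a$ as in Lemma~\ref{L:airy}. Define
\[
Q^0_\omega(y)=c_\omega K_0(\sqrt\omega e^y),\qquad c_\omega=e^{(1-s)\ell(\omega)-c_0}=C\omega^{\frac{1-s}2}.
\]

\begin{proposition}\label{P:limit}
Let $\alpha_n\to0$, and let $u_n\in\cN(\Lambda)$ be nonzero solutions to the corresponding equations. Along a subsequence, there exist $\vartheta\in\R$ and $\omega\sim1$ such that, locally uniformly,
\[
w_n(t,y)\to e^{i(\omega t+\vartheta)}Q^0_\omega(y)\qtq{and}q[w_n(t)]\to e^{i(\omega t+\vartheta)}c_\omega .
\]
\end{proposition}

\begin{proof}
\step{Step 1. Compactness.} By \eqref{bounds} and \eqref{poincare}, we have $|w_n|\lesssim\langle y\rangle$ for $y\leq0$. Moreover, $w_n$ is bounded in $L^\infty_tH^1_{loc}$, and $\partial_tw_n$ is bounded in $L^\infty_tH^{-1}_{loc}$. Along a subsequence, $w_n\to w$ locally uniformly, and
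\begin{equation}\label{2d}
ie^{2y}\partial_tw+w''=0 .
\end{equation}
The limit has bounded mass and satisfies $\mathcal E(R)\lesssim R^{-1/2}$.

By \eqref{poincare}, $q[w_n(t)]$ converges locally uniformly to the bounded continuous function $q(t)=\lim_{y\to-\infty}w(t,y)/|y|$. Also by \eqref{poincare}, the uniformly bounded functions
\[
W_n(t,\eta)=\beta^{1/3}w_n(t,\beta^{-1/3}\eta)
\]
converge to $q(t)a(\eta)$ in $L^2(\eta<0)$. Using $\int a^2=4$ and \eqref{bounds}, we deduce
\begin{equation}\label{KP}
\lim\beta\cK(u_n(t))=\lim\beta\cP(u_n(t))=|q(t)|^2 .
\end{equation}

\step{Step 2. The boundary condition.} We multiply \eqref{weq} by $\varphi$ and integrate over $y<0$. In the sense of distributions in $t$, this gives
\[
w_n(t,0)=-i\partial_t\int_{-\infty}^0e^{2y}w_n\varphi\,dy-\frac\mu{1-s}\int_{-\infty}^0e^{\beta^{2/3}\eta}\,\frac{|W_n|^\alpha-1}\alpha\,W_na_\beta\,d\eta .
\]
The last integrand is $\mathcal O(e^\eta)$. Passing to the limit, we get
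\[
w(t,0)=i\partial_t\int_{-\infty}^0ye^{2y}w\,dy+p(t),\qquad p=-\tfrac1{1-s}q(\log|q|+c_0).
\]
On the other hand, \eqref{2d} shows that $w$ is asymptotic to an affine function of $y$ as $y\to-\infty$, and the last identity determines its constant term. Thus, after testing with any Schwartz function of $t$,
\begin{equation}\label{expansion}
w=-qy+p+\mathcal O(e^y)\qtq{and}w'=-q+\mathcal O(e^y)\qtq{as}y\to-\infty .
\end{equation}

\step{Step 3. The absence of radiation.} Let $\chi\in C_c^\infty(\R\setminus\{0\})$. Let $e_\nu$ solve $e_\nu''=\nu e^{2y}e_\nu$, and set $\Psi=\int\chi(\nu)e^{-i\nu t}e_\nu\,d\nu$. By \eqref{2d}, the Wronskian
\[
\int(w\Psi'-w'\Psi)\,dt=\int(v\Phi_r-v_r\Phi)\,dt,\qquad\Phi=r^{1/2}\Psi,
\]
is independent of $r$. We show that it vanishes in two cases.

First, suppose $\chi$ is supported in $\nu>0$ and $e_\nu=K_0(\sqrt\nu r)$. Then $\Psi$ decays exponentially in $r$, so the Wronskian is zero.

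Second, suppose $\chi$ is supported in $\nu<0$, and $e_\nu$ is $J_0(|\nu|^{1/2}r)$ or $Y_0(|\nu|^{1/2}r)$. Plancherel gives $\|\langle t/r\rangle\Phi(\cdot,r)\|_{L^2_t}\lesssim_\chi1$ for $r\geq1$. Hence $\int\|\Phi(t)\|_{L^2(R,2R)}\,dt\lesssim_\chi R$. We average the Wronskian against a smooth bump on $(R,2R)$ and integrate by parts in the first term. This bounds it by a multiple of $\mathcal E(R)+R^{-1}$, which tends to zero.

Evaluating these Wronskians at $y=-\infty$ by \eqref{expansion}, we find
\[
\hat p=\hat q=0\ \text{ on }(-\infty,0),\qquad\hat p+\ell(\nu)\hat q=0\ \text{ on }(0,\infty).
\]

Next, by \eqref{2d} and \eqref{expansion}, the time averages $T^{-1}\int\chi(t/T)w\,dt$ agree with those of $-qy+p$ up to $o(1)$, locally uniformly in $y$. Since $w$ has bounded mass, $p$ and $q$ have mean zero.

Lemma~\ref{L:rigid} now shows that $q=0$ or $q=c_\omega e^{i(\omega t+\vartheta)}$. The pair $(q,p)$ determines $w$, because each band-limited piece of $w$ solves a Volterra equation from $y=-\infty$. So $w=0$ or $w=e^{i(\omega t+\vartheta)}Q^0_\omega$.

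\step{Step 4. The limit is nonzero.} In both cases $|q|$ is constant. We insert \eqref{KP} into \eqref{virial} and let $n\to\infty$, then $T\to\infty$, and then $R\to\infty$. This gives
\[
\lim4E(u_n)=\tfrac s{1-s}|q|^2 .
\]
The same argument applies to any time translates of $u_n$, and these have the same energy. By Proposition~\ref{P:bounds} and Lemma~\ref{L:size}, we can choose translates with $\beta\cK(u_n(0))\gtrsim1$. By \eqref{KP}, we obtain $\lim E(u_n)\gtrsim1$. Hence $|q|\sim1$ for the original sequence, and $\omega\sim1$.
\end{proof}

We write $\dot Q_\omega=\partial_\omega Q_\omega$, and we measure distances by
\[
d(f)=\beta^{1/2}\|f\|_{L^2_y}+\|f\|_\cX .
\]

\begin{corollary}\label{C:close}
There is a compact interval $\cI\subset(0,\infty)$, depending only on $s$ and $\Lambda$, such that
\[
\lim_{\alpha\to0}\ \sup_{0\neq u\in\cN(\Lambda)}\ \sup_{t\in\R}\ \inf_{\vartheta\in\R,\ \omega\in\cI}d\bigl(w(t)-e^{i\vartheta}Q_\omega\bigr)=0.
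\]
Uniformly for $\omega$ in compact subsets of $(0,\infty)$, we have $Q_\omega\to Q^0_\omega$ and $\dot Q_\omega\to\dot Q^0_\omega$ locally uniformly in $y$, and
\begin{equation}\label{Qbounds}
\cV(Q_\omega)\leq\cV_0+C\beta,\qquad|\dot Q_\omega|\lesssim(1+r)Q_\omega,\qquad\sum_{k=0}^2|\partial_\omega^kQ_\omega|\lesssim\langle y\rangle e^{-cr}.
\end{equation}
\end{corollary}

\begin{proof}
By Lemma~\ref{L:size}, $e^{i\omega t}Q_\omega\in\cN(\Lambda')$ for some fixed $\Lambda'$. Proposition~\ref{P:limit} then gives $Q_\omega\to Q^0_\omega$ and $q[Q_\omega]\to c_\omega$. The first claim follows from Proposition~\ref{P:limit}, \eqref{poincare} and \eqref{bounds}.

The first bound in \eqref{Qbounds} follows from \eqref{envelope}. The equation $Q_\omega''=(\frac14-\cV(Q_\omega)+\omega r^2)Q_\omega$ gives convergence in $C^1_{loc}$. It also gives exponential decay by the maximum principle, and $|Q_\omega'|\lesssim(1+r)Q_\omega$ by Harnack's inequality. Since $2\omega\dot Q_\omega=(\partial_y+1-s)Q_\omega$, the remaining claims follow.
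\end{proof}

\section{Modulation analysis and local smoothing}\label{Sec:modulation}

In this section, $u$ is a solution obeying \eqref{Lambda} on $[0,\infty)$, with $0\notin\cA(u)$. We write $w=r^{1/2}u^\circ$ and $g=(F(u)-F(u^\circ))^\circ$, so that
\[
(i\partial_t+\Delta)u^\circ+F(u^\circ)=-g.
\]
The symbol $o(1)$ denotes a quantity that tends to zero as $\alpha\to0$, uniformly in $u$. We enlarge $\cI$ slightly.

\subsection{Modulation}

\begin{proposition}[Modulation]\label{P:modulation}
There exist $T_0=T_0(u,\alpha)$ and $C^1$ functions $\theta:[T_0,\infty)\to\R$ and $\omega:[T_0,\infty)\to\cI$ such that $z=w-e^{i\theta}Q_\omega$ satisfies, for $t\geq T_0$,
\begin{gather}
\Re(e^{-i\theta}z,Q_\omega)=\Im(e^{-i\theta}z,\dot Q_\omega)=0,\qquad d(z)=o(1),\label{orth}\\
|z|\lesssim\beta^{-1/3},\qquad\cV(w)\leq\cV_0+C\beta,\label{env2}\\
|\theta'-\omega|+|\omega'|\leq o(1)\beta^{1/2}\|z\|_{L^2_y}+\Gamma(t).\label{modeq}
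\end{gather}
Here $\Gamma\in L^2(T_0,\infty)$, $\Gamma\leq\beta$, and $\Gamma(t)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:omega}, as $t\to\infty$ the function $w(t)$ approaches, in $L^2_y\cap L^\infty_y$, the set of values of nonzero elements of $\cN(\Lambda)$. By \eqref{crude}, $\cV(w)\leq\beta$ for $y$ larger than some $Y_\alpha$. For $y\leq Y_\alpha$ and $t$ large, we may use \eqref{bounds} and \eqref{envelope}. This gives \eqref{env2}.

By Corollary~\ref{C:close}, for large $t$ the function $w(t)$ is within $o(1)$ of some $e^{i\vartheta}Q_\omega$ in the distance $d$. By \eqref{Qbounds}, pairing with $\partial_\omega^kQ_\omega$ for $k\leq2$ is uniformly bounded on $\cX$. Moreover, $d(\dot Q_\omega)\lesssim1$ and
\[
-(Q_\omega,\dot Q_\omega)=\tfrac s{2\omega}M(Q_\omega)\sim1 .
\]
The implicit function theorem therefore provides locally unique parameters satisfying \eqref{orth}. They are $C^1$ because $u\in C^1_tH^{-1}$ and $Q_\omega,\dot Q_\omega\in H^1$.

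Let $L_-=-\Delta+\omega-V(Q_\omega)$ and $L_+=L_--\alpha V(Q_\omega)$. Viewed as a function on $\R^3$, $\zeta=e^{-i\theta}z$ solves
\[
i\partial_t\zeta-L_+\Re\zeta-iL_-\Im\zeta=(\theta'-\omega)(Q_\omega+\zeta)-i\omega'\dot Q_\omega-r^{-5/2}\mathcal R-e^{-i\theta}g .
\]
In the variable $y$, the remainder is
\[
\mathcal R=\bigl(\cV(Q_\omega+\zeta)-\cV(Q_\omega)\bigr)(Q_\omega+\zeta)-\alpha\cV(Q_\omega)\Re\zeta .
\]
We claim that
\begin{equation}\label{remainder}
|\mathcal R|\lesssim\alpha|z|^2/Q_\omega .
\end{equation}
If $|z|\leq\frac12Q_\omega$, this follows from Taylor's theorem. Otherwise it follows from $|x_1^\alpha-x_2^\alpha|\leq\alpha\max\{x_1,x_2\}^\alpha|\log(x_1/x_2)|$, since both potentials are bounded.

We now differentiate the orthogonality conditions and use $L_-Q_\omega=0$ and $L_+\dot Q_\omega=-Q_\omega$. By \eqref{Qbounds} and \eqref{remainder}, this gives
\[
|\theta'-\omega|+|\omega'|\lesssim\alpha\int(1+e^y)|z|^2\,dy+\sup_{\omega\in\cI}\bigl(|\langle g,Q_\omega\rangle|+|\langle g,\dot Q_\omega\rangle|\bigr).
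\]
Since $z$ has bounded mass, the first term is at most $C(d(z)+\beta^{1/2})\beta^{1/2}\|z\|_{L^2_y}$. The second term lies in $L^2_t$ by Lemma~\ref{L:perp}. It tends to zero, because $F$ is weakly continuous and the elements of $\cA(u)$ are radial. Increasing $T_0$, we obtain \eqref{modeq}.
\end{proof}

\subsection{The linearized limit problem}
For $\nu\in\R$, let $k=\sqrt\nu$ if $\nu\geq0$ and $k=-i|\nu|^{1/2}$ if $\nu<0$. The retarded solution to $ie^{2y}\partial_tZ+Z''-\frac14Z=-f$ is given by $\hat Z(\nu)=G_\nu\hat f(\nu)$, and we write $Z=Gf$. The kernel of $G_\nu$ is
\[
G_\nu(y,y')=\frac{\sinh(kr_<)\,e^{-kr_>}}{k\sqrt{rr'}},
\]
where $r_<$ and $r_>$ are the smaller and larger of $r=e^y$ and $r'=e^{y'}$. It satisfies
\begin{equation}\label{kernel}
|G_\nu(y,y')|\leq e^{-|y-y'|/2}\min\bigl\{1,(|k|r_<)^{-1}\bigr\}.
\end{equation}
By Schur's test, $G_\nu$ is uniformly bounded on $\cX$. As a map $\cH\to\cX$, it is Hilbert--Schmidt. By dominated convergence, this map is norm-continuous in $\nu$ and tends to zero as $|\nu|\to\infty$.

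\begin{lemma}[No neutral modes]\label{L:modes}
For each $\eps>0$ there exists $C_\eps$ such that the following holds. For $\omega\in\cI$, $\lambda\in\R$ and $\zeta_\pm\in\cH$,
\begin{align*}
\sum_\pm\|\zeta_\pm\|_\cX\leq\eps\sum_\pm\|\zeta_\pm\|_\cH&+C_\eps\sum_\pm\|\zeta_\pm-\tfrac14G_{\omega\pm\lambda}\zeta_\pm\|_\cX\\
&+C_\eps\bigl(|(\zeta_++\bar\zeta_-,Q^0_\omega)|+|(\zeta_+-\bar\zeta_-,\dot Q^0_\omega)|\bigr).
\end{align*}
\end{lemma}

\begin{proof}
Suppose not, and normalize a sequence of counterexamples in $\cX$. It is bounded in $\cH$. By the properties of $G_\nu$, the values of $\lambda$ stay bounded, and a subsequence converges strongly in $\cX$. We obtain $\zeta_\pm\in\cH$, not both zero, for which all the terms multiplying $C_\eps$ vanish. By scaling and symmetry, we may take $\omega=1$ and $\lambda\geq0$.

A solution $\zeta\in\cH$ to $\zeta=\frac14G_\nu\zeta$ satisfies $\zeta''=\nu e^{2y}\zeta$. We claim that it is a multiple of $e_\nu$, where $e_\nu=K_0(kr)$ for $\nu\neq0$ and $e_0=1$. For $\nu\geq0$, the other solutions do not belong to $\cH$. For $\nu<0$, the formula for $G_\nu$ gives $(\partial_r+k)(r^{1/2}\zeta)\to0$ as $r\to\infty$, and this selects $K_0(kr)$.

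Green's identity gives
\[
\int_0^\infty K_0(kr)K_0(mr)\,r\,dr=\frac{\log(k/m)}{k^2-m^2},
\]
while $\int_0^\infty K_0(mr)\,r\,dr=m^{-2}$. In particular, $(e_\nu,Q^0_1)\neq0$ for all $\nu$. Differentiating at $m=1$, we find
\[
\sigma(\nu):=\frac{2(e_\nu,\dot Q^0_1)}{(e_\nu,Q^0_1)}=1-s+\frac2{\nu-1}-\frac2{\log\nu}.
\]
Here $\log\nu=2\log k$, and the values at $\nu=0$ and $\nu=1$ are the limiting ones.

The two orthogonality conditions thus have a nonzero solution only if
\[
0=\tfrac12\bigl(\sigma(1+\lambda)+\overline{\sigma(1-\lambda)}\bigr)=1-s-\frac1{\log(1+\lambda)}-\frac1{\overline{\log(1-\lambda)}} .
\]
For $\lambda>1$, the right-hand side is not real. For $0\leq\lambda\leq1$, it is at most $-s$. Indeed, by the convexity of $x\mapsto x^{\tau-1}$,
\[
\frac1{\log(1+\lambda)}+\frac1{\log(1-\lambda)}=\int_0^1\frac{(1+\lambda)^\tau-(1-\lambda)^\tau}\lambda\,d\tau\geq\int_0^12\tau\,d\tau=1 .
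\]
In both cases we have a contradiction.
\end{proof}

\subsection{Local smoothing}

\begin{proposition}\label{P:smoothing}
If $\alpha$ is sufficiently small, depending only on $s$ and $\Lambda$, then $z\in L^2([T_0,\infty);L^2_y)$.
\end{proposition}

\begin{proof}
Suppose that this fails for a sequence of solutions with $\alpha\to0$.

\step{Step 1. Reduction to a local norm.} Let $I=[T_0,T_1]$ and $Z=\mathbf 1_Iz$. Then $Z=Z_0+Gf$, where
\[
f=\mathbf 1_I\Bigl[\cV(w)w-\cV(Q_\omega)e^{i\theta}Q_\omega+e^{2y}e^{i\theta}\bigl(i\omega'\dot Q_\omega-(\theta'-\omega)Q_\omega\bigr)\Bigr].
\]
The term $Z_0$ consists of the retarded waves generated by $\mathbf 1_Ig$, $z(T_0)$ and $z(T_1)$. By Strichartz, Lemma~\ref{L:perp} and the mass bound,
\[
\|Z_0\|_{L^2_tL^2_y}+\|\Gamma\|_{L^2_t}\leq C_u,
\]
where $C_u$ may depend on $u$ and $\alpha$ but not on $T_1$.

Define
\[
X=\beta^{1/2}\|Z\|_{L^2_tL^2_y}+\|Z\|_{L^2_t\cH},\qquad\Theta=\|\theta'-\omega\|_{L^2(I)}+\|\omega'\|_{L^2(I)} .
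\]
By assumption, we can choose $T_1$ so large that $X\geq C_u/\beta$. Then $\Theta=o(1)X$ by \eqref{modeq}.

Let $m(y)$, $m_0(y)$ and $h(y)$ be the $L^2_t$ norms of $Z$, $Z_0$ and $f$ at the point $y$. By \eqref{env2} and \eqref{Qbounds},
\[
h\leq(\cV_0+A\beta)m+C\Theta e^{-|y|}
\]
for some fixed $A$. Let $n=e^{-|\cdot|/2}*h$. Then $n\in H^1(\R)$ and $-n''+\frac14n=h$. By Plancherel and \eqref{kernel}, we have $m\leq n+m_0$. Multiplying the equation for $n$ by $n$, we obtain
\[
\int|n'|^2+(\tfrac14-\cV_0-A\beta)n^2\lesssim\int(m_0+\Theta e^{-|y|})n\lesssim(\beta^{-1/2}C_u+\Theta)\|n\|_* .
\]
We also have $\|n\|_{L^2(-Y,Y)}\lesssim\|m\|_\cX+\Theta$. Proposition~\ref{P:coercive} now gives
\[
X\lesssim\|n\|_*+C_u\lesssim\|Z\|_{L^2_t\cX}+o(1)X .
\]
Hence $X\lesssim\|Z\|_{L^2_t\cX}$.

\step{Step 2. The limit equation.} On a fixed compact set of $y$, we have $Q_\omega\sim1$ and $\cV(Q_\omega)=\frac14+o(1)$. By \eqref{remainder} and \eqref{env2}, we also have $|\mathcal R|\lesssim\alpha^{2/3}|z|$ there. Outside such a set, we use $\cV_0\lesssim1$ and the fact that the weight of $\cX$ decays faster than that of $\cH$. It follows that $\|f-\frac14Z\|_{L^2_t\cX}=o(1)X$.

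Dividing $Z$ by $X$, we arrive at
\begin{equation}\label{Zprops}
\|Z\|_{L^2_t\cH}\leq1,\qquad\|Z\|_{L^2_t\cX}\gtrsim1,\qquad\|Z-\tfrac14GZ\|_{L^2_t\cX}=o(1).
\end{equation}

\step{Step 3. Freezing the parameters.} Fix $\chi\in C_c^\infty(-1,1)$ with $\|\chi\|_{L^2}=1$, and fix a large number $\varrho$. For $\tau\in\R$, set
\[
Z_\tau(t)=\varrho^{-1/2}\chi\bigl(\tfrac{t-\tau}\varrho\bigr)Z(t).
\]
Then $\int\|Z_\tau\|^2d\tau=\|Z\|^2$ in both $L^2_t\cH$ and $L^2_t\cX$. By Plancherel in $t$ and $\tau$,
\[
\int\|GZ_\tau-(GZ)_\tau\|_{L^2_t\cX}^2\,d\tau\sim\iint|\hat\chi(\xi)|^2\|(G_{\nu+\xi/\varrho}-G_\nu)\hat Z(\nu)\|_\cX^2\,d\xi\,d\nu\leq\delta(\varrho).
\]
Here $\delta(\varrho)\to0$ as $\varrho\to\infty$, by the uniform continuity of $G_\nu:\cH\to\cX$.

By \eqref{orth} and \eqref{modeq}, $|\theta'-\omega|+|\omega'|=o(1)$ uniformly in $t$. Thus, for fixed $\varrho$, there exist $\omega_\tau\in\cI$ and $\vartheta_\tau\in\R$ such that
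\[
\omega(t)=\omega_\tau+o(1)\qtq{and}\theta(t)=\omega_\tau t+\vartheta_\tau+o(1)
\]
on the support of $Z_\tau$. By \eqref{orth} and Corollary~\ref{C:close}, the function $\zeta_\tau=e^{-i(\omega_\tau t+\vartheta_\tau)}Z_\tau$ satisfies
\[
|\Re(\zeta_\tau(t),Q^0_{\omega_\tau})|+|\Im(\zeta_\tau(t),\dot Q^0_{\omega_\tau})|\leq o(1)\|Z_\tau(t)\|_\cH .
\]

We apply Lemma~\ref{L:modes} with $\omega=\omega_\tau$ and
\[
\zeta_\pm=\hat\zeta_\tau(\pm\lambda)=e^{-i\vartheta_\tau}\hat Z_\tau(\omega_\tau\pm\lambda).
\]
The two pairings in that lemma are, up to constant factors, the Fourier transforms of the two quantities just estimated. Squaring, integrating in $\lambda$ and $\tau$, and using \eqref{Zprops}, we find
\[
1\lesssim\eps^2+C_\eps^2\bigl(\delta(\varrho)+o(1)\bigr).
\]
We choose $\eps$ small, then $\varrho$ large, and finally let $\alpha\to0$. This gives a contradiction.
\end{proof}

\section{Proof of the main result}\label{Sec:closure}

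\begin{proof}[Proof of Theorem~\ref{T:main}]
We may assume $u\neq0$ and, after rescaling, $M(u)=1$. By \eqref{hyp}, $u$ is bounded in $H^1$, so $T_+=\infty$. By Lemma~\ref{L:size}, after a time translation $u$ obeys \eqref{Lambda} on $[0,\infty)$, with $\Lambda=\Lambda(s,L)$. We take $\alpha$ small depending on $s$ and $\Lambda$.

By Proposition~\ref{P:omega} and Corollary~\ref{C:close}, the nonzero elements $f\in\cA(u)$ satisfy $d(f)\gtrsim1$. The function $d$ is weakly continuous on $\cA(u)$, by the last claim of Proposition~\ref{P:omega}. Since $\cA(u)$ is connected, either $\cA(u)=\{0\}$ or $0\notin\cA(u)$.

Suppose first that $\cA(u)=\{0\}$. Then $\|V(u(t))\|_{L^{3/2}}\to0$. The endpoint Strichartz estimate gives $u\in L^2_tL^6_x$ and $F(u)\in L^2_tL^{6/5}_x$. Hence $e^{-it\Delta}u(t)\to u_+$ in $L^2$. By Lemma~\ref{L:tight}, the convergence holds in $H^1$. This is case i).

Suppose now that $0\notin\cA(u)$, and let $S(t)=e^{i\theta(t)}Q_{\omega(t)}$ be as in Proposition~\ref{P:modulation}. We have
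\begin{align*}
-(i\partial_t+\Delta)(u-S)={}&[F(u)-F(u^\circ)]+[F(u^\circ)-F(S)]\\
&+e^{i\theta}\bigl(i\omega'\dot Q_\omega-(\theta'-\omega)Q_\omega\bigr).
\end{align*}
All three terms belong to $L^2_tL^{6/5,2}_x$ on $[T_0,\infty)$. For the first, this is Lemma~\ref{L:perp}. For the second, we use Proposition~\ref{P:smoothing} and the bound $|F(u^\circ)-F(S)|\lesssim r^{-2}|u^\circ-S|$. For the third, we use Proposition~\ref{P:smoothing} and \eqref{modeq}.

Thus $e^{-it\Delta}(u-S)$ converges in $L^2$. As $S(t)$ lies in a compact subset of $H^1$, the limit is $u_+$, and Lemma~\ref{L:tight} upgrades the convergence to $H^1$:
\[
\lim_{t\to\infty}\|u(t)-e^{i\theta(t)}Q_{\omega(t)}-e^{it\Delta}u_+\|_{H^1}=0 .
\]

Conservation of mass now gives
\[
\lim_{t\to\infty}\omega(t)^{-s}M(Q)=M(u)-M(u_+).
\]
Hence $\omega(t)$ converges to some $\omega_+\in\cI$. Finally, $\|r^{-1}e^{it\Delta}u_+\|_{L^2}\to0$, so $\|z(t)\|_{L^2_y}\to0$. By \eqref{modeq}, $\theta'(t)\to\omega_+$. This is case ii).
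\end{proof}

\end{document}
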